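\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{dfn}[equation]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\DIV}{\operatorname{div}}
\newcommand{\inrad}{\operatorname{inrad}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{The Order of Local Asymmetry\\ and of the Inner Radius of Nodal Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\vphi_\lambda$ be a Laplace eigenfunction on a closed smooth $n$-manifold, and let $B$ be a ball centered at one of its zeros. We prove that $\{\vphi_\lambda>0\}$ fills a fraction at least $c\lambda^{-(n-2)/4}$ of $B$ if $n\geq3$, and at least $c/\log\lambda$ if $n=2$. The second bound is optimal. For $n\geq 3$ the loss of a power is unavoidable: we construct smooth metrics on $S^n$ with $\Vol\{\vphi_\lambda>0\}\leq\lambda^{-c}$ along a sequence of eigenfunctions. We also show that Charron's lower bound for the inner radius of nodal domains is sharp in every dimension $n\geq3$.
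\end{abstract}

\section{Introduction and Main Results}

Throughout, $(M,g)$ is a closed connected $C^\infty$ Riemannian manifold of dimension $n\geq2$, $\Delta=-\DIV\nabla$, and $\vphi_\lambda\not\equiv0$ is a real solution of $\Delta\vphi_\lambda=\lambda\vphi_\lambda$ with $\lambda>0$. Call a geodesic ball $B$ \emph{deep} if $\vphi_\lambda$ vanishes somewhere in the concentric ball $\frac12B$. Mangoubi \cite{Man} proved that the positivity set occupies a fraction at least $c\lambda^{-(n-1)/2}$ of every deep ball. Our first result more than halves the exponent.

\begin{thm}\label{thm:asym}
There is $c=c(M,g)>0$ such that for every deep ball $B$
$$\frac{\Vol(\{\vphi_\lambda>0\}\cap B)}{\Vol(B)}\geq
\begin{cases}c/\log(2+\lambda),&n=2,\\ c\,\lambda^{-(n-2)/4},&n\geq3.\end{cases}$$
\end{thm}

On surfaces, Nazarov, Polterovich and Sodin \cite{NPS} obtained the lower bound $c/(\log\lambda\sqrt{\log\log\lambda})$, and gave examples on the round sphere where the ratio is at most $C/\log\lambda$. Theorem~\ref{thm:asym} closes this gap.

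In higher dimensions there are two reasons to hope for a logarithmic bound. First, Wang \cite{Wan} recently proved the sharp bound $c(\log(1+N))^{1-n}$ for Euclidean harmonic functions with doubling index $N$. His proof uses analyticity. Second, the \emph{quasi-symmetry} estimate $\Vol\{\vphi_\lambda>0\}\geq c$ holds for real analytic metrics by Donnelly and Fefferman \cite{DF}, and on smooth surfaces by work of Logunov and Nazarov reported in \cite{MW}. We show that for smooth metrics both the logarithmic bound and quasi-symmetry are false.

\begin{thm}\label{thm:power}
For every $n\geq3$ there is $c_n>0$ with the following property. Every $C^\infty$ neighborhood of the round metric on $S^n$ contains a smooth metric which has eigenfunctions $\vphi_{\lambda_j}$, $\lambda_j\to\infty$, with
$$\Vol(\{\vphi_{\lambda_j}>0\})\leq\lambda_j^{-c_n}.$$
\end{thm}

Thus the worst local asymmetry is logarithmic for $n=2$ and polynomial for $n\geq3$. The optimal exponent lies between $c_n$ and $(n-2)/4$; we do not determine it.

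The application of local asymmetry in \cite{Man} was a polynomial lower bound on the inner radius of a nodal domain $\Omega_\lambda$, that is, of a component of $\{\vphi_\lambda\neq0\}$. This bound was improved to $c\lambda^{-1/2}(\log\lambda)^{-(n-2)/2}$ in \cite{ChM}, and then as follows. Put
$$\rho_3(\lambda)=(\log\log\lambda)^{-1/2},\qquad \rho_n(\lambda)=(\log\lambda)^{-(n-3)/2}\quad(n\geq4).$$

\begin{thm}[Charron \cite{Cha}]\label{thm:charron}
If $n\geq3$ and $\lambda$ is large, every nodal domain satisfies $\inrad(\Omega_\lambda)\geq c(M,g)\rho_n(\lambda)/\sqrt\lambda$.
\end{thm}

Charron gives examples on tori with inner radius $o(\lambda^{-1/2})$, without a rate, and asks for the optimal lower bound. The answer is that his bound is optimal.

\begin{thm}\label{thm:inrad}
Let $n\geq3$. Every sufficiently large eigenvalue $\lambda$ of the round sphere $S^n$ has an eigenfunction with a nodal domain satisfying
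$$\inrad(\Omega_\lambda)\leq C_n\,\rho_n(\lambda)/\sqrt\lambda .$$
\end{thm}

\paragraph{Sources of the Methods.}
The proof of Theorem~\ref{thm:asym} combines Wolff's method of tilting a Carleman weight \cite{Wol} with the notion of stable growth from \cite{LPS}, which is also used in \cite{Wan}. The use of $L^q$ bounds to estimate volumes follows \cite{CoM}, and the comparison of positive and negative parts is in the spirit of \cite{JN}. The chain of discs used for $n=2$ is an argument of Domar's type, as in \cite{ChM}. Theorem~\ref{thm:inrad} uses obstacles of small capacity, as in \cite{Cha}, and the duality between Runge approximation and propagation of smallness, as in \cite{RS}.

Theorem~\ref{thm:power} uses the scheme of OpenAI's counterexample to Yau's nodal upper bound \cite{OA1}. The Hessian condition on a weight, its preservation under transverse corrugation, the random sum of wave packets, the correction of the metric and the passage to one fixed metric all appear there. The companion paper \cite{OA2} obtains a power-law excess of nodal volume for $n\geq5$. We add the construction of wells, in which the sign is prescribed, and an iteration over about $\log\lambda$ scales which controls all but a polynomially small part of the volume for every $n\geq3$. We prove all the steps of the scheme that we need.

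\paragraph{Organization of the Paper.}
Section~\ref{sec:tools} collects the tools. Section~\ref{sec:stable} treats solutions of stable growth, and Section~\ref{sec:asym} deduces Theorem~\ref{thm:asym}. Theorem~\ref{thm:inrad} is proved in Section~\ref{sec:inrad}, and Theorem~\ref{thm:power} in Sections~\ref{sec:weights} and~\ref{sec:eigen}. Two auxiliary lemmas are proved in Section~\ref{sec:aux}. The positive constants $c,C$ may change from line to line.

\section{Estimates on the Wavelength Scale}\label{sec:tools}

Take a ball of radius at most $c/\sqrt\lambda$ in normal coordinates and dilate it to the Euclidean ball $B_4$. The eigenfunction becomes a solution of
\begin{equation}\label{eq:local}
\Delta u=\kappa u\quad\text{in }B_4,
\end{equation}
where $\kappa\geq0$ is small and the metric is uniformly elliptic with uniformly bounded derivatives. These properties persist on dilating any smaller ball. Set
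$$N(x,s)=\log\frac{\sup_{B(x,2s)}|u|}{\sup_{B(x,s)}|u|}.$$
The growth bound of Donnelly and Fefferman \cite{DF} states that
\begin{equation}\label{eq:DF}
N(x,s)\leq C\sqrt\lambda .
\end{equation}

\begin{lem}\label{lem:basic}
There is $N_0\geq1$ such that, whenever $B(x,4s)\subset B_4$:

(a) if $N(x,s)\geq N_0$, then $u$ has a zero in $B(x,3s)$;

(b) if $u$ has a zero in $B(x,3s)$, then
$\Vol(\{u>0\}\cap B(x,4s))\geq cs^ne^{-N(x,2s)}$.
\end{lem}
\begin{proof}
Part (a) is Harnack's inequality. For (b), which is essentially in \cite{Man}, take $x=0$ and $s=1$. Let $m=\sup_{B_{7/2}}u^+$, and let $w$ solve \eqref{eq:local} with boundary value $1$, so that $1\leq w\leq2$. Harnack's inequality for $mw-u$ gives $\sup_{B_3}|u|\leq Cm$. The local maximum principle \cite[Theorem 9.20]{GT} gives $m\leq C\int_{B_4}u^+\leq C\Vol(\{u>0\})\sup_{B_4}|u|$.
\end{proof}

\begin{thm}[{Wolff \cite[Lemma 1]{Wol}}]\label{thm:wolff}
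Let $\mu\neq0$ be a finite positive measure with compact support in $\RR^n$, and let $\mathcal B\subset\RR^n$ be a convex body. There are points $k_j\in\mathcal B$ and pairwise disjoint convex bodies $E_j$ such that $E_j$ carries at least half the mass of $e^{k_j\cdot x}d\mu$, and $\sum_j\Vol(E_j)^{-1}\geq c(n)\Vol(\mathcal B)$.
\end{thm}

Let $q=2n/(n-2)$ if $n\geq3$ and $q=4$ if $n=2$, and let $\sigma=\frac12-\frac1q$. The next lemma is proved in Section~\ref{sec:aux}.

\begin{lem}\label{lem:fourier}
For $R\geq1$ and real $f\in C_c^\infty(\RR^n)$ put
$$\|f\|_X=\|m\hat f\|_2,\qquad m(\xi)=1+|\xi_1|+R^{-1}\big||\xi|^2-R^2\big|.$$
Then $\|f\|_q\leq CR^{\sigma(n-2)/2}\|f\|_X$ and $\|f\|_2\leq C\|f^+\|_2+CR^{-1}\|f\|_X$.
\end{lem}

\section{Positivity Volume under Stable Growth}\label{sec:stable}

\begin{prop}\label{prop:stable}
Let $B(x,4s)\subset B_4$ and $N\geq N_0$. If $N(x,s)\geq N$ and $N(x,2s)\leq64N$, then
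$$\Vol(\{u>0\}\cap B(x,4s))\geq cs^nN^{-(n-2)/2}.$$
\end{prop}

\begin{proof}
We may take $x=0$, $s=1$ and $\sup_{B_2}|u|=1$. By Lemma~\ref{lem:basic} we may assume that $h=1/N$ is small. We have $|u|\leq e^{-N}$ on $B_1$ and $|u|\leq e^{64N}$ on $B_4$.

\emph{Step 1: a family of quasimodes.} Fix a smooth function $b$ with $b(t)=t/4$ for $t\leq5/2$, $b'\geq1/4$ and $b(3)\geq65$. Fix a cutoff $\chi\geq0$ supported in $\{1/2<|x|<7/2\}$ and equal to $1$ on $\{3/4\leq|x|\leq3\}$. For $|p|\leq1/100$ put
$$\psi=b(|x|)+p\cdot x,\qquad w=w_p=\chi e^{-N\psi}u.$$
On the support of $\chi$ we have $c\leq|\nabla\psi|\leq C$. There is a point with $1\leq|x|\leq2$ where $|u|=1$. The interior estimate in the ball of radius $1/4$ around it gives $\|w\|_2\geq ce^{-0.6N}$. On the support of $\nabla\chi$ we have $e^{-N\psi}(|u|+|\nabla u|)\leq Ce^{-0.9N}$. Write
$$h^2e^{-N\psi}\Delta e^{N\psi}=A-T,\quad A=h^2\Delta-|\nabla\psi|^2,\quad T=h\big(2\langle\nabla\psi,\nabla\rangle-\Delta\psi\big).$$
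The preceding bounds give $\|(A-T)w\|_2\leq Ch^2\|w\|_2$.

With respect to the Riemannian volume, $A$ is symmetric and $T$ is antisymmetric. Pairing $(A-T)w$ with $w$ gives $\|h\nabla w\|_2\leq C\|w\|_2$. The commutator $[A,T]$ is $h$ times a second order operator in $h\nabla$ with bounded smooth coefficients. Hence $2\langle Aw,Tw\rangle=\langle[A,T]w,w\rangle=O(h)\|w\|_2^2$, and
\begin{equation}\label{eq:quasi}
\|Aw\|_2+\|Tw\|_2\leq C\sqrt h\,\|w\|_2 .
\end{equation}
Elliptic regularity now gives $\|h^2\nabla^2w\|_2\leq C\|w\|_2$.

\emph{Step 2: non-concentration.} Take a partition of unity $\sum\chi_j^2=1$, $\chi_j\geq0$, adapted to a grid of mesh $\sqrt h$. Let $A_j,T_j$ be the operators $-h^2g^{ab}\partial_a\partial_b-|\nabla\psi|^2$ and $2h\langle\nabla\psi,\nabla\rangle$ with coefficients frozen at a point of the support of $\chi_jw$. Freezing the coefficients and commuting with $\chi_j$ both produce errors of order $\sqrt h$. So \eqref{eq:quasi} yields
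$$\sum_j\big(\|A_j\chi_jw\|_2^2+\|T_j\chi_jw\|_2^2\big)\leq Ch\|w\|_2^2 .$$
Dilate by $R=h^{-1/2}$. After a further linear change of variables, bounded together with its inverse, the symbols of $h^{-1/2}A_j$ and $h^{-1/2}T_j$ are $(|\xi|^2-R^2)/R$ and $i\xi_1$, up to constant factors comparable to $1$. Apply Lemma~\ref{lem:fourier} to each $\chi_jw$, square, and sum, using $\|w\|_q^2\leq\sum\|\chi_jw\|_q^2$. With $v=h^{n/2}R^{-(n-2)/2}=h^{(3n-2)/4}$ we get
$$\|w\|_q\leq Cv^{-\sigma}\|w\|_2,\qquad\|w\|_2\leq C\|w^+\|_2+C\sqrt h\|w\|_2 .$$
Thus $\|w^+\|_q\leq Cv^{-\sigma}\|w^+\|_2$. By H\"older's inequality, any set $E$ which carries half the mass of $(w_p^+)^2dx$ satisfies $\Vol(E\cap\{u>0\})\geq cv$.

\emph{Step 3: tilting.} Apply Theorem~\ref{thm:wolff} to $(w_0^+)^2dx$ and the ball $\{-2Np:|p|\leq1/100\}$. Each $E_j$ contains a part of $\{u>0\}$ of volume at least $cv$. In particular $\Vol(E_j)\geq cv$, so there are at least $cN^nv$ of these disjoint sets. Therefore $\Vol(\{u>0\})\geq cN^nv^2=cN^{-(n-2)/2}$.
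\end{proof}

\section{Local Asymmetry of Eigenfunctions}\label{sec:asym}

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
The nodal set is $C/\sqrt\lambda$-dense in $M$. Hence, as in \cite[Section 5]{Man}, a fixed fraction of any deep ball is filled by disjoint balls of radius at most $c/\sqrt\lambda$ centered at zeros. It suffices to bound from below the volume of $P=\{u>0\}\subset B_4$, where $u$ satisfies \eqref{eq:local}, \eqref{eq:DF} and $u(0)=0$.

\emph{The case $n\geq3$.} Put $D_j=N(0,2^{1-j})$. Let $j\geq0$ be the first index for which $D_j\leq64N_0$ or $D_{j+1}\geq D_j/64$. Then $D_i\leq64^{-i}D_0$ for $i\leq j$.

If $D_j\leq64N_0$, Lemma~\ref{lem:basic}(b) gives $\Vol(P)\geq c2^{-jn}$. Here either $j=0$, or $D_{j-1}>64$ and so $64^j\leq D_0$. Thus $\Vol(P)\geq c(1+D_0)^{-n/6}$, and $n/6\leq(n-2)/2$. Otherwise Proposition~\ref{prop:stable} applies with $s=2^{-j}$ and $N=D_j/64$, and gives
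$$\Vol(P)\geq c2^{-jn}(64^{-j}D_0)^{-(n-2)/2}\geq cD_0^{-(n-2)/2}.$$
In both cases \eqref{eq:DF} completes the proof.

\emph{The case $n=2$.} Call a disc $B(y,t)$ \emph{dense} if $\Vol(P\cap B(y,t))\geq\theta t^2$, where $\theta$ is a small constant. We may assume that all dense discs have $t\leq1/10$. With $s_0\in(0,1/10]$ to be chosen, put
$$s(x)=\max\Big\{s_0,\ \sup_{B(y,t)\text{ dense}}\big(t-|x-y|/100\big)\Big\},\qquad a(x)=N(x,s(x)).$$
The function $s$ is $\frac1{100}$-Lipschitz, and $B(x,4s(x))$ is never dense. If $\theta$ is small enough, Lemma~\ref{lem:basic}(b) and Proposition~\ref{prop:stable} therefore show that
$$N(0,2s(0))>64N_0,\qquad N(x,2s(x))>64a(x)\ \text{ if }|x|\leq1,\ a(x)\geq N_0 .$$

Given $|x|\leq1$, take equally spaced points $y_0=x,\dots,y_8$, where $y_8$ maximizes $|u|$ on $\overline{B(x,4s(x))}$. Since $B(y_{i+1},s(y_{i+1}))\subset B(y_i,2s(y_i))$, some $y_i$ has $a(y_i)\geq N(x,2s(x))/8$. Starting from $x_0=0$ we thus obtain points with $|x_{i+1}-x_i|\leq4s(x_i)$ and $a(x_i)\geq8^iN_0$ for $i\geq1$. By \eqref{eq:DF}, this sequence leaves the unit disc within $L=C\log(2+\lambda)$ steps, where $C$ does not depend on $s_0$.

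Choose $s_0=1/(16L)$. The images of the closed discs $\overline{B(x_i,4s(x_i))}$ under $x\mapsto|x|$ cover $[0,1]$, and those with $s(x_i)=s_0$ cover length at most $1/2$. For each other $i$ there is a dense disc $B(z_i,t_i)$ with $t_i-|x_i-z_i|/100\geq s(x_i)/2$, and so $B(x_i,4s(x_i))\subset B(z_i,100t_i)$. Vitali's lemma, applied to the discs $B(z_i,100t_i)$, gives at most $L$ disjoint dense discs with $\sum t_i\geq c$. Hence $\Vol(P)\geq\theta\sum t_i^2\geq c/L$.
\end{proof}

\section{Nodal Domains with Small Inner Radius}\label{sec:inrad}

We make a zonal harmonic negative near a finely branched tree by subtracting a potential of small mass. We then approximate the result by a spherical harmonic.

\begin{proof}[Proof of Theorem~\ref{thm:inrad}]
Let $\lambda=l(l+n-1)$. Multiply the round metric by $\lambda$ and use normal coordinates at a pole. The equation becomes $\Delta u=u$, and the metric tends to the Euclidean one on compact sets as $l\to\infty$. The zonal harmonic $Z$ of degree $l$ with $Z(0)=1$ satisfies $|Z|\leq1$ and tends to the regular radial solution of the Euclidean equation. So we can fix $R$ with $Z\leq-c_0<0$ on $\partial B_R$ for large $l$. Let $\Gamma(x,y)$ be a fundamental solution of $\Delta-1$ which depends only on the distance from $x$ to $y$. We choose it so that on any fixed ball, uniformly in $l$,
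$$c|x-y|^{2-n}-C\leq\Gamma(x,y)\leq C|x-y|^{2-n}.$$

\emph{The tree.} Let $L=\beta\log l$, where $\beta$ is a small constant. Let $J$ be the largest integer with $4^J\leq\delta L^{n-3}$ if $n\geq4$, and with $4^J\leq\delta\log L$ if $n=3$. Here $\delta$ is another small constant. Then $2^{-J}\leq C\rho_n(\lambda)$.

The edge of generation $0$ joins the origin to a point $y_*$ with $|y_*|=3R+2$. For $1\leq j\leq J$, the $2^{nj}$ edges of generation $j$ join the centers of the dyadic subcubes of $[-R,R]^n$ of generation $j$ to the centers of their parents. Put
$$L_j=2^{-(J-j)/n}L\geq\sqrt L,\qquad t_j=2^{-j}/L_j .$$
The \emph{tube} of an edge of generation $j$ is its open $t_j$-neighborhood. Let $K$ be $\overline{B_R}$ with all the tubes removed.

\emph{The potential.} Let $\mu$ be the measure on the tree whose linear density on an edge of generation $j$ is $At_j^{n-3}$ if $n\geq4$, and $A/\log L$ if $n=3$. Then $\int|x-y|^{2-n}d\mu(y)\geq cA$ on the closed tubes. The mass of $\mu$ is at most $CA\sum_j4^jL_j^{3-n}$ if $n\geq4$, and at most $CA\sum_j4^j/\log L$ if $n=3$. In both cases $\|\mu\|\leq CA\delta$. Set
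$$F=Z-\int\Gamma(\cdot,y)\,d\mu(y).$$
Fix $A$ large and then $\delta$ small. Then $F\leq-1$ on the closed tubes and $F\leq-c_0/2$ on $\partial B_R$. Since $\int_{B_R}|F-Z|\leq C\|\mu\|$, we also have $F(x_0)\geq1/2$ at some $x_0\in B_R$. This point lies in the interior of $K$.

\emph{Approximation.} Let $\nu$ be a signed measure on $K$, of total variation at most $1$, which annihilates the spherical harmonics of degree $l$. Put $U(y)=\int\Gamma(x,y)\,d\nu(x)$.

For $|y-y_*|\leq1$, expand the bounded solution $\Gamma(\cdot,y)$ on $B_{3R}$ in harmonics on $S^{n-1}$. The terms of angular degree $m\leq l$ are restrictions of spherical harmonics of degree $l$ on $S^n$. For $m>l$ the radial factor solves
$$-f''-(n-1)\frac{a'}af'+\Big(\frac{m(m+n-2)}{a^2}-1\Big)f=0,\qquad a(t)=\sqrt\lambda\sin\frac t{\sqrt\lambda}.$$
On $(0,3R]$ the potential is positive and $t^{l/2}$ is a supersolution, so $|f(t)|\leq(t/3R)^{l/2}|f(3R)|$. By orthogonality and interior estimates, the sum of these terms is $O(e^{-cl})$ on $\overline{B_R}$. Thus $|U|\leq Ce^{-cl}$ on $B(y_*,1)$.

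The function $U$ solves $\Delta U=U$ in the tubes, and $|U|\leq Ct_J^{2-n}\leq L^C$ in the tubes of half the width. We use the three-ball inequality (see \cite{ARRV}): for a fixed $\vartheta\in(0,1)$,
$$\sup_{B(y,2t)}|U|\leq C\Big(\sup_{B(y,t)}|U|\Big)^\vartheta\Big(\sup_{B(y,4t)}|U|\Big)^{1-\vartheta}.$$
Apply it along the edges, with $t=t_j/8$ in generation $j$. Any point of the tree is reached from $y_*$ in at most $C\sum L_j\leq CL$ steps. Hence $|U|\leq L^C\exp(-cle^{-CL})$ on the tree, which tends to $0$ if $\beta$ is small.

It follows that $\int F\,d\nu=-\int U\,d\mu\to0$ uniformly in $\nu$. By the Hahn--Banach theorem there are spherical harmonics $\vphi$ of degree $l$ with $\sup_K|\vphi-F|\to0$. For large $l$ we have $\vphi(x_0)>0$ and $\vphi<0$ on $\partial K$. The nodal domain of $x_0$ therefore lies in $K$. The vertices of the tree are $C2^{-J}$-dense in $B_R$, so its inner radius is at most $C2^{-J}$ in the rescaled metric.
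\end{proof}

\section{Weights with Many Wells}\label{sec:weights}

From now on $n\geq3$. On $S^n\subset\RR^{n+1}$ let $z=x_1+ix_2$, and let $d=\arccos|z|$ be the round distance to the great circle $\{|z|=1\}$. Let $\mathcal G$ be the set of smooth metrics which lie in a fixed small open $C^5$ neighborhood of the round metric and are round near this circle. Fix $g\in\mathcal G$, and let $\lambda=k^2=l(l+n-1)$ with $l$ large depending on $g$. The constants $c,C$ in this section depend only on $n$.

We shall build an eigenfunction out of waves of size $e^V$. Such waves exist where
$$S(V)=\frac{\nabla^2V(\nabla V,\nabla V)}{k^2+|\nabla V|^2}+\max_{|\tau|=1,\ \tau\perp\nabla V}\nabla^2V(\tau,\tau)$$
is positive. With small constants $a,a'>0$ to be chosen, put
$$\omega=k^{-a},\qquad d_0=\omega^{a'},\qquad\eta=\omega^{40},\qquad V_0=-\tfrac k2\sin^2d-\tfrac k4d_0^4 .$$
For the round metric, taking $\tau$ in the direction of $\arg z$ gives $S(V_0)\geq k(\sin^2d-\sin^2d\cos^2d)=k\sin^4d$, and $S(V_0)=k$ where $z=0$. By Taylor's formula, $g$ and its first derivatives differ from the round ones by a small multiple of $d^4$. Hence
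\begin{equation}\label{eq:V0}
S(V_0)\geq ckd^4\quad\text{for the metric }g.
\end{equation}

\begin{dfn}\label{dfn:supp}
A function $V$ is \emph{supported} at $x$ if there are a radius $\varrho\leq d_0/12$ and a quadratic polynomial $\pi$ in normal coordinates at $x$ such that $\pi(x)=V(x)$, $\pi\leq V$ on $B(x,\varrho)$, and, with $\Lambda=(k^2+|\nabla\pi(x)|^2)^{1/2}$,
$$|\nabla^2\pi(x)|\leq\Lambda/\varrho,\qquad S(\pi)(x)\geq\eta\Lambda/\varrho,\qquad\varrho\Lambda\geq\eta^{-20}.$$
\end{dfn}

The aim of this section is the following statement.

\begin{prop}\label{prop:weight}
For suitable $a,a'$ and all large $l$ there are a $k^C$-Lipschitz function $V$ and a smooth function $A\geq0$ on $S^n$ such that:

(a) $V=V_0$ and $A=0$ on $\{d\leq4d_0\}$;

(b) $V$ is supported at every point of $\{d\geq d_0/3\}$;

(c) for each fixed $j$ and large $l$, $|\nabla^jA|\leq k^{C_j}(A+e^V)$ and $|\nabla^j(\Delta-\lambda)A|\leq e^{V-k^c}$;

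(d) $A\geq e^{V+k^c}$ outside a set of volume at most $k^{-c}$.
\end{prop}

\paragraph{Cells.}
We obtain $V$ by modifying $V_0$ in smaller and smaller cubes, taken in stereographic charts of two complementary hemispheres. Let $Q$ be a cube with side $r$ and center $x_Q$, and let $V$ be the current weight. Put
$$G=|\nabla V(x_Q)|,\qquad D=rG,\qquad W=(V-V(x_Q))/D,$$
assuming $G>0$. We measure $W$ and its modifications \emph{in the units of $Q$}: the cube is dilated to a unit cube, the metric is $r^{-2}g$, and $k$ is replaced by $k/G$ in the definition of $S$. Then $|\nabla W(x_Q)|=1$ and $S(V)=(G/r)S(W)$. The metric coefficients are constant up to an error $O(r)$ in $C^3$.

Fix a small constant $\eps_0$. The \emph{levels} are the numbers $\eps_0^{(9/8)^j}$, $j=0,1,\dots$ A \emph{cell} is a cube $Q$ together with a level $\eps$, such that $r\leq\eps^9$, $W$ is smooth on $Q$, and
$$|\nabla^2W|\leq\eps^8\ \text{ and }\ |\nabla^3W|\leq\eps^{11}\ \text{ on }Q,\qquad S(W)(x_Q)\geq\eps^{10}.$$
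Call a function $U$ \emph{$K$-regular} on a set if it is smooth there and
$$K^{-1}\leq|\nabla U|\leq K,\qquad|\nabla^2U|,\ |\nabla^3U|\leq K,\qquad S(U)\geq K^{-1}.$$
A change of units proves the following rule.
\begin{equation}\label{eq:zoom}
\parbox{0.82\textwidth}{If $U$ is $K$-regular on a subcube of relative side in $[\eps'^9/2,\eps'^9]$, where $\eps'\leq1/(2K^2)$ is a level, then this subcube is a cell of level $\eps'$ for $U$.}
\end{equation}

A \emph{step} on a cell $Q$ replaces $W$ by $U=W+\psi$, where $|\psi|\leq1$ and $\psi$ is supported in the concentric cube $(1-\omega)Q$. It also selects non-overlapping cells $Q'\subset(1-\omega)Q$ for the new weight, the \emph{children} of $Q$. Their parameters are marked by primes, and they are required to satisfy
\begin{equation}\label{eq:child}
\eps'^9/2\leq r'/r\leq\eps'^9,\qquad1/2\leq G'/G\leq C,\qquad D'\leq D/2 .
\end{equation}

\paragraph{Two Kinds of Steps.}
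The first step improves the level on most of the cell and increases the gradient on average.

\begin{lem}[Corrugation]\label{lem:corr}
On a cell of level $\eps\geq\omega$ there is a step for which $U$ is $\eps^{-11}$-regular on $Q$ and
\begin{equation}\label{eq:gain}
\int_Q|\nabla U|^{-1}\leq(1-c\eps^{14})\int_Q|\nabla W|^{-1}.
\end{equation}
The children tile $(1-\omega)Q$. They have level $\min(\eps^{8/9},\eps_0)$, except for a family of relative volume at most $C\eps$ whose level lies in $[\eps^{25},\eps^{24}]$. The constants do not depend on $\eps_0$.
\end{lem}

\begin{proof}
Let $\nu=\nabla W(x_Q)$, and let $\tau$ attain the maximum in $S(W)(x_Q)$. Since $n\geq3$, there is a linear function $y$ with $dy(\nu)=dy(\tau)=0$ and $|dy|=1$ at $x_Q$. Choose a smooth $1$-periodic function $f$ with $f''=1$ outside an interval of length $\eps$ in each period, and with $|f|+|f'|+\eps|f''|+\eps^2|f'''|\leq C$. Choose a cutoff $\chi$ supported in $(1-\eps)Q$ and equal to $1$ on $(1-2\eps)Q$, with $|\nabla^j\chi|\leq C\eps^{-j}$ for $j\leq3$. Put
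$$\delta=\eps^7,\qquad\psi=\delta^2\chi f(y/\delta).$$
Then $\nabla U=\nu+O(\delta)$, $|\nabla^3\psi|\leq C\eps^{-9}$, and
$$\nabla^2\psi=\chi f''\,dy\otimes dy+\delta f'(d\chi\otimes dy+dy\otimes d\chi)+O(\eps^{12}).$$
At each point there is a unit vector $\tau'=\tau+O(\delta)$ orthogonal to $\nabla U$. For $X=\nabla U$ and $X=\tau'$ we have $dy(X)=O(\delta)$, and so $\nabla^2\psi(X,X)=O(\eps^{12})$. Also, $\nabla^2W$ varies by $O(\eps^{11})$ on $Q$. Hence $S(U)\geq\eps^{10}-C\eps^{11}\geq\eps^{11}$, which proves the regularity.

Where $\chi=1$ and $f''=1$ we have $\nabla^2U=dy\otimes dy+O(\eps^8)$ and $\nabla^3U=O(\eps^9)$, so $U$ is $2$-regular. Tile $(1-\omega)Q$ by cubes of the size which \eqref{eq:zoom} prescribes for the level $\min(\eps^{8/9},\eps_0)$. Their side is at most $\eps\delta$. Those not contained in $\{\chi=1,\ f''=1\}$ therefore have relative volume at most $C\eps$. Subdivide these into cells of level $\eps^{(9/8)^{27}}$, using \eqref{eq:zoom} with $K=\eps^{-11}$.

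Finally, $\langle\nabla W,\nabla\psi\rangle=O(\delta^2/\eps)$, so
$$|\nabla U|^{-1}=|\nabla W|^{-1}-\frac{\langle\nabla W,\nabla\psi\rangle}{|\nabla W|^3}-\frac{|\nabla\psi|^2}{2|\nabla W|^3}+O(\delta^3).$$
After integration by parts, the second term contributes $O(\delta^2\eps^8)$ to the integral. The third contributes at most $-c\delta^2$. This gives \eqref{eq:gain}.
\end{proof}

The second step digs a well of a fixed relative size. Its constants may depend on $\eps_0$.

\begin{lem}[Well]\label{lem:well}
There is a constant $b>0$ with the following property. Let $Q$ be a cell of level $\eps_0$ with $r\leq1/k$. In the units of $Q$, let $x$ be affine coordinates centered at $x_Q$ and orthonormal there. Then $\{|x|\leq3b\}\subset\frac12Q$, and there is a step such that:

(a) $U\leq-2.9b$ on the \emph{hole} $H_Q=\{|x|\leq b^2\}$, and $U\geq-2.6b$ on the \emph{shell} $\{2b\leq|x|\leq2.5b\}$;

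(b) at each point of $Q$, $U$ is touched from below by a function which is $C$-regular on the part of $Q$ within distance $c$ of that point;

(c) the children fill $(1-\omega)Q\setminus H_Q$ up to a null set and satisfy $D'\leq bD/100$, and for every $t$ those of level at most $t$ have relative volume at most $Ct$.
\end{lem}

\begin{proof}
Assume $\nabla W(0)=e_1$. Fix a cutoff $0\leq\chi\leq1$ supported in $B_2$ and equal to $1$ on $B_1$, and a constant $r_1$ with $B_{2r_1}\subset\frac12Q$. We shall choose $\alpha$ small, and then $\beta$ small. Put $b=\beta^3$ and
$$\rho_\pm=\big((x_2\pm b^2)^2+x_3^2+\dots+x_n^2\big)^{1/2},$$
$$U_\pm=W+\alpha\chi(x/r_1)\rho_\pm+\beta\chi(x/\beta)\sqrt{\rho_\pm}-3b\chi(x/b),\qquad U=\max(U_+,U_-).$$
Then $U=U_\pm$ where $\pm x_2\geq0$. On the hole $U=-3b+O(\beta^4)$, and on the shell $U\geq W\geq-2.6b$. This proves (a).

For (b) we show that $U_\pm$ is $C$-regular, with $|\nabla U_\pm|\geq1/2$, where $\rho=\rho_\pm\geq b^2/2$. The upper bounds are clear once $\beta$ is fixed. For the lower bounds we may compute in the Euclidean metric, since the resulting error is $O(1/k)$.

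If $|x|\geq2\beta$, only the first perturbation is present. Its gradient is $O(\alpha)$, and its Hessian is at least $-C\alpha$ because $\rho$ is convex. Since $S(W)\geq\eps_0^{10}/2$ on $Q$, we get $S(U_\pm)\geq\eps_0^{10}/4$ and $|\nabla U_\pm|\geq3/4$ for small $\alpha$.

If $|x|\leq2\beta$, then $\rho\leq3\beta$. Put $m_1=\frac12\beta\chi(x/\beta)\rho^{-3/2}$ and $m=m_1+\alpha/\rho$. Let $\Pi$ be the projection onto the orthogonal complement of $e_1$ and $\nabla\rho$; it is nonzero since $n\geq3$. Then
\begin{align*}
\nabla U_\pm&=e_1+m\rho\nabla\rho+O\big(\sqrt\beta+\mathbf 1_{\{|x|\leq2b\}}\big),\\
\nabla^2U_\pm&=m\Pi-\tfrac12m_1\,d\rho\otimes d\rho+O\big(\rho^{-1/2}+\beta^{-3}\mathbf 1_{\{|x|\leq2b\}}\big).
\end{align*}
For $|x|\leq2b$ we have $m\rho\geq c\beta^{-1/2}$ and $m\geq c\beta^{-7/2}$. So, as $\beta\to0$, the two errors are uniformly $o(1+m\rho)$ and $o(m)$. Hence $|\nabla U_\pm|\geq3/4$, and some unit vector orthogonal to $\nabla U_\pm$ lies within $o(1)$ of the range of $\Pi$. This gives $S(U_\pm)\geq m-m_1/2-o(m)\geq m/4$, and (b) follows.

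For (c), take a Whitney decomposition of the interior of $(1-\omega)Q$ with $H_Q$ and $\{x_2=0\}$ removed. The Whitney cubes of side at most $t$ have relative volume at most $Ct$. By \eqref{eq:zoom}, cut a Whitney cube of side $t$ into cells of the largest level $\eps'$ with $\eps'^9\leq t$ and $\eps'\leq\eps_1$. Here the constant $\eps_1$ is so small that \eqref{eq:zoom} applies and $D'\leq bD/100$. Since $\eps'\geq ct^{1/8}$, (c) follows.
\end{proof}

\paragraph{Two Monotone Quantities.}
For a cell put $\Psi(Q)=\eps^{-1}r^{-1/100}$. We claim that, for all small $s>0$,
\begin{equation}\label{eq:Psi}
\sum_{Q'}\Vol(Q')\Psi(Q')^s\leq\Vol(Q)\Psi(Q)^s
\end{equation}
for a corrugation at a level $\eps<\eps_0$, and also for a well.

In such a corrugation the ordinary children have $\Psi'/\Psi\leq\eps^{1/9}(2\eps^{-8})^{1/100}\leq1/2$, and the exceptional ones have $\Psi'/\Psi\leq\eps^{-27}$. For $s=1/54$ the ratio of the two sides of \eqref{eq:Psi} is thus at most $2^{-1/54}+C\sqrt\eps\leq1$. This is our last condition on $\eps_0$. Smaller $s$ follow by H\"older's inequality. For a well, Lemma~\ref{lem:well}(c) shows that the ratio is at most $C$ when $s=1/54$, and at most $1-c$ when $s=0$. By H\"older's inequality it is at most $C^{54s}(1-c)^{1-54s}\leq1$ for small $s$.

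In a corrugation at level $\eps_0$ we have $\Psi'/\Psi\leq\eps_0^{-27}$. Fix $s$ so small that also $\eps_0^{-27s}(1-c\eps_0^{14})\leq1$, with $c$ from \eqref{eq:gain}. Then \eqref{eq:gain}, \eqref{eq:Psi} and the Cauchy--Schwarz inequality show that every corrugation satisfies
\begin{equation}\label{eq:Phi}
\sum_{Q'}\Phi(Q')\leq\Phi(Q),\qquad\Phi(Q):=\Big(\Vol(Q)\Psi(Q)^s\int_Q|\nabla V|^{-1}\Big)^{1/2}.
\end{equation}
Here $V$ is the weight at the time when the cell is created. Note that $\Phi(Q)$ is comparable to $\Vol(Q)(\Psi^s/G)^{1/2}$. We put $\gamma=s/100$.

\begin{proof}[Proof of Proposition~\ref{prop:weight}]
By \eqref{eq:V0}, $V_0/k$ is $Cd_0^{-4}$-regular on $\{4d_0\leq d\leq\pi/2-d_0\}$, in the units $r=1$, $G=k$. By \eqref{eq:zoom}, this set contains non-overlapping \emph{initial cells} which cover $S^n$ up to volume $Cd_0$ and have $\eps,\,r,\,G/k\geq d_0^C$. They satisfy $\sum\Phi\leq d_0^{-C}k^{-1/2}$. Fix $a'$ so that $d_0^{C}\geq\omega^{1/4}$ for these constants $C$.

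Call a cell \emph{large} if $r>\omega/k$. A child of a large cell which is not itself large is a \emph{root}. We process the cells generation by generation, by the following rules.
\begin{enumerate}
\item Any cell with $\eps<\omega$ is discarded.
\item A large cell or a root is discarded if $G<\omega kr^{-\gamma}$.
\item A descendant of a root $Q_*$ is discarded if $r<k^{-\gamma/4}r_*$, where $r_*$ is the side of $Q_*$.
\item Every other cell is \emph{treated}. It receives a well if it is not large and has level $\eps_0$. Otherwise it is corrugated.
\end{enumerate}
A treated root has $r_*\geq\omega^{11}/k$. By \eqref{eq:child}, its descendants have $G/G_*\geq r/r_*$. So, if $a$ is small, all treated cells satisfy
\begin{equation}\label{eq:treated}
r\geq k^{-2},\qquad G\geq\omega k,\qquad D\geq\omega^{12}k^{\gamma/2}\geq k^{\gamma/3}.
\end{equation}
There are $O(\log k)$ generations and at most $k^C$ treated cells, and $G\leq k^C$ throughout. The final weight $V$ is therefore $k^C$-Lipschitz. It equals $V_0$ on $\{d\leq4d_0\}$.

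\emph{The holes fill most of the sphere.} Almost every point of an initial cell lies in a hole, in a margin $Q\setminus(1-\omega)Q$ of a treated cell, or in a discarded cell. In each generation the margins have volume $O(\omega)$, and by the two lemmas Rule 1 discards volume $O(\omega^{1/25})$. A cell discarded by Rule 2 has $\Phi\geq c\Vol(Q)(\omega k)^{-1/2}$. By \eqref{eq:Phi}, these cells have total volume $O(\omega^{1/4})$. A cell discarded by Rule 3 has $\Psi\geq\omega k^{\gamma/400}\Psi(Q_*)$. By \eqref{eq:Psi}, these cells have total volume $O((\omega k^{\gamma/400})^{-s})$. For small $a$, the complement of the holes thus has volume at most $k^{-c}$.

\emph{The weight is supported.} Given $x$, let $Q$ be the last treated cell with $x\in(1-\omega/2)Q$. A treated child $Q'$ has $r'\geq\omega^9r/2$, and all later changes in it take place in $(1-\omega)Q'$. So, in the units of $Q$, the final weight equals $U$ within distance $\omega^{11}$ of $x$. On this ball $U$ has an $\omega^{-11}$-regular minorant which touches it at $x$. Take the second order Taylor polynomial of this minorant in normal coordinates $y$ at $x$, and subtract $\omega^{12}|y|^2$. The result lies below $U$ for $|y|\leq\omega^{24}$ and has $S\geq\omega^{11}/2$ at $x$.

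In the original units take $\varrho=\omega^{24}r$. By \eqref{eq:treated}, $G/2\leq\Lambda\leq CG/\omega$ and $\varrho\Lambda\geq\omega^{24}k^{\gamma/3}/2$. The conditions of Definition~\ref{dfn:supp} follow if $a$ is small enough. If there is no such $Q$ and $d(x)\geq d_0/3$, then $V=V_0$ on $B(x,\omega^3)$. The same argument then applies to $V_0/k$ by \eqref{eq:V0}, with $r=1$ and $k\leq\Lambda\leq2k$.

\emph{The function $A$.} For a cell $Q$ which received a well, put $c_Q=V(x_Q)-2.75bD$, where $V(x_Q)$ is the value before that step. By Lemma~\ref{lem:well}(c) and \eqref{eq:child}, the later steps change the weight in $Q$ by at most $bD/50$. So the final weight satisfies
$$V\leq c_Q-bD/10\ \text{ on the hole},\qquad V\geq c_Q+bD/10\ \text{ on the shell}.$$
Let $w_Q$ solve $\Delta w_Q=\lambda w_Q$ in $\{|x|<3b\}$ with boundary value $1$. Since $kr\leq\omega$, we have $1\leq w_Q\leq2$. Let $\chi_Q\geq0$ be a cutoff equal to $1$ for $|x|\leq2b$ and supported in $\{|x|<2.5b\}$. Put $A=\sum_Qe^{c_Q}\chi_Qw_Q$. Each term solves the equation outside its shell, and $D\geq k^{\gamma/3}$. Interior estimates for $w_Q$ now give (c), and (d) holds on the union of the holes.
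\end{proof}

\section{From Weights to Eigenfunctions}\label{sec:eigen}

Let $V$ and $A$ be as in Proposition~\ref{prop:weight}. Fix a large integer $m$, and take $l$ large depending on $m$ and $g$. In bounds of the form $k^C$ and $k^{C_j}$, \emph{the exponents do not depend on $m$}. The following lemma is proved in Section~\ref{sec:aux}.

\begin{lem}[Wave packets]\label{lem:packet}
If $V$ is supported at $x$, there are real functions $w_{x,0},\dots,w_{x,n}\in C_c^\infty(B(x,\varrho))$ such that
$$|\nabla^jw_{x,i}|\leq k^{C_j}e^V,\qquad|\nabla^j(\Delta-\lambda)w_{x,i}|\leq k^{-2m}e^V\qquad(j\leq m),$$
and the matrix with rows $e^{-V(x)}(w_{x,i},\nabla w_{x,i})(x)$ has an inverse of norm at most $k^C$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
\emph{Step 1: an approximate eigenfunction.} Take a maximal $k^{-C}$-separated set in $\{d\geq d_0/3\}$. If $C$ is large, then at every point of this region the packets of the nearest point of the set still have the invertibility property of Lemma~\ref{lem:packet}. Let $w$ be the sum of all these packets with independent coefficients, uniformly distributed in $[-1,1]$. It vanishes on $\{d\leq d_0/4\}$.

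For large $l$ the metric is round on $\{d\leq4d_0\}$, so $Y=\re z^l$ solves $\Delta Y=\lambda Y$ there. On this set $|Y|+|\nabla Y|\geq|z|^l$, and
\begin{equation}\label{eq:cross}
V-l\log|z|=\tfrac k4(d^4-d_0^4)+O(kd_0^6+1).
\end{equation}
Let $\chi_0$ be a cutoff equal to $1$ for $d\leq2d_0$ and to $0$ for $d\geq3d_0$. Put
$$u=\chi_0Y-A+w,\qquad E=\chi_0|z|^l+A+e^V,\qquad f=(\Delta-\lambda)u .$$
By \eqref{eq:cross}, $|z|^l\leq e^{V-k^c}$ where $\chi_0$ varies. Hence $|\nabla E|\leq k^CE$ and
\begin{equation}\label{eq:upper}
|\nabla^ju|\leq k^{C_j}E,\qquad|\nabla^jf|\leq k^{-m}E\qquad(j\leq m).
\end{equation}
By Proposition~\ref{prop:weight}(d), $\Vol(\{u\geq0\})\leq k^{-c}$ for every choice of the coefficients. We claim that for some choice
\begin{equation}\label{eq:jet}
|u|+|\nabla u|\geq k^{-C}E\quad\text{on }S^n.
\end{equation}
Where $E\geq k^{C'}e^V$, with $C'$ large, this always holds, because either $Y$ or $A$ dominates. The remaining set $X$ is not random, and it lies in $\{d\geq d_0/2\}$ by \eqref{eq:cross}. At a fixed point of $X$, condition on all the coefficients except those of the nearest $n+1$ packets. The probability that $|u|+|\nabla u|\leq te^V$ there is then at most $k^Ct^{n+1}$. By \eqref{eq:upper}, it suffices to avoid this event on a $tk^{-C}$-net of $X$. Such a net needs at most $k^Ct^{-n}$ points. Taking for $t$ a large negative power of $k$ proves \eqref{eq:jet}.

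\emph{Step 2: correction near the critical points.} Call a tensor \emph{small} if, for any prescribed $j$, its $C^j$ norm is at most $k^{-j}$ once $m$ and $l$ are large. Let $\theta$ be a smooth function of $|\nabla u|^2/(u^2+|\nabla u|^2)$, equal to $1$ where $|\nabla u|\leq|u|$ and to $0$ where $|\nabla u|\geq2|u|$. By \eqref{eq:upper} and \eqref{eq:jet}, $\theta f/u$ is small. Put $\nu=(n+2)/(n-2)$. The operator $\Delta+(\nu-1)\lambda$ has an inverse of norm $O(1/\lambda)$ on each Sobolev space $H^j$. The contraction principle therefore gives a smooth solution of
$$\Delta\psi+\lambda(\psi^\nu-\psi)=(\theta f/u)\psi$$
with $\psi-1$ small. Replace $\psi-1$ by its product with a cutoff which vanishes for $d\leq d_0/16$ and equals $1$ for $d\geq d_0/8$. For $g_1=\psi^{4/(n-2)}g$ and $u_1=u/\psi$ we have
$$f_1:=(\Delta_{g_1}-\lambda)u_1=\psi^{-\nu-1}\big[\psi f-u\big(\Delta\psi+\lambda(\psi^\nu-\psi)\big)\big].$$
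This is $0$ for $d\leq d_0/16$, and $\psi^{-\nu}(1-\theta)f$ for $d\geq d_0/8$. In between, $u=Y$ and $|\nabla Y|\geq l|Y|\tan d\geq|Y|$. So $f_1$ is supported in $\{|\nabla u|\geq|u|\}$, and on that set $|\nabla u_1|\geq k^{-C}E$.

\emph{Step 3: correction elsewhere.} Working in the metric $g_1$, put
$$F=f_1/|\nabla u_1|^2,\qquad\rho=1-\lambda^{-1}\DIV(F\nabla u_1).$$
Then $Fu_1$ and $\rho-1$ are small, and direct computation gives
$$-\DIV\big((1+Fu_1)\nabla u_1\big)=\lambda\rho u_1 .$$
Define $g_2$ by multiplying $g_1$ by $\alpha=\rho/(1+Fu_1)$ on the line of $\nabla u_1$, and by $(\rho^2/\alpha)^{1/(n-1)}$ on its orthogonal complement. This metric is smooth, since both factors equal $1$ near the critical points. Its volume density relative to $g_1$ is $\rho$, so the last equation says that $\Delta_{g_2}u_1=\lambda u_1$. The difference $g_2-g$ is small. On $\{d<d_0/16\}$ the metric $g_2$ is round and $u_1=Y$.

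\emph{Step 4: making $\lambda$ simple.} Suppose that $v$ is a second, linearly independent, eigenfunction with eigenvalue $\lambda$. Take a small ball $O$ in $\{d_0/32<d<d_0/16\}$; there $\nabla u_1\neq0$. If $\nabla v$ were parallel to $\nabla u_1$ throughout $O$, then locally $v=\phi(Y)$, with $\phi''|\nabla Y|^2=\lambda(Y\phi'-\phi)$. But $|\nabla Y|^2=l^2(|z|^{2l-2}-Y^2)$ is not a function of $Y$ on any open set. So $\phi''=0$ and $v$ would be a multiple of $u_1$ locally, hence globally by unique continuation.

Since $n\geq3$, there is therefore a symmetric trace-free endomorphism field $T$, supported in $O$, with $T\nabla u_1=0$ and $\int\langle T\nabla v,\nabla v\rangle\neq0$. The metrics $g_2(e^{-tT}\cdot,\cdot)$ have the same volume form and keep $u_1$ as an eigenfunction with eigenvalue $\lambda$. By first order perturbation theory, the multiplicity of $\lambda$ drops for small $t\neq0$. Repeating this in other balls makes $\lambda$ simple.

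\emph{Step 5: one metric.} We have found $c_n>0$ with the following property. Given $g\in\mathcal G$ and $j$, there is a metric in $\mathcal G$, arbitrarily $C^\infty$-close to $g$, with a simple eigenvalue $\lambda>j$ and an eigenfunction satisfying $\Vol(\{\vphi_\lambda\geq0\})<\lambda^{-c_n}$. A simple eigenvalue and its eigenfunction, in the uniform norm, depend continuously on the metric. So this property persists on a closed $C^\infty$ neighborhood of the new metric. Start from the round metric and apply this for $j=1,2,\dots$, choosing nested closed neighborhoods whose diameters tend to zero. Their common point is the required metric.
\end{proof}

\section{Proofs of the Auxiliary Lemmas}\label{sec:aux}

\begin{proof}[Proof of Lemma~\ref{lem:fourier}]
For dyadic $T\geq1$ let $f_T$ be the part of $f$ with frequencies in $\{T\leq m<2T\}$. Then $\|f_T\|_2\leq CT^{-1}\|f\|_X$. Writing $\xi=(\xi_1,\xi')$, these frequencies satisfy $|\xi_1|\leq2T$ and $||\xi'|-R|\leq4T$. If $n=2$ they fill an area at most $CT^2$. So $\|f_T\|_4\leq CT^{1/2}\|f_T\|_2$, and we sum over $T$.

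Let $n\geq3$. The Stein--Tomas theorem \cite[Chapter IX]{Ste} for the sphere of radius $t$ in $\RR^{n-1}$ states that $\|(F\,dS)^\vee\|_{L^q(\RR^{n-1})}\leq Ct^{1/q}\|F\|_{L^2(dS)}$. For $T\leq R$, integration in $t$ gives $\|f_T(x_1,\cdot)\|_q\leq CR^{1/q}T^{1/2}\|f_T(x_1,\cdot)\|_2$. Bernstein's inequality in $x_1$ then gives
$$\|f_T\|_q\leq CR^{1/q}T^{1/2+\sigma}\|f_T\|_2\leq CR^{1/q}T^{\sigma-1/2}\|f\|_X .$$
This is summable in $T$, and $1/q=\sigma(n-2)/2$. Where $m\geq R$ we have $|\xi|\leq2m$, so the rest of $f$ is handled by Sobolev's inequality.

For the second estimate, fix $t$ such that the mean of $e^{ix\cdot\xi}$ over the sphere $|x|=t$ equals $-c<0$ when $|\xi|=1$. Let $\mathcal M$ be the spherical mean at radius $t/R$. Its multiplier is radial and $(C/R)$-Lipschitz, so $\|\mathcal Mf+cf\|_2\leq CR^{-1}\|f\|_X$. It remains to take norms in $cf^-\leq\mathcal M(f^+)+|\mathcal Mf+cf|$.
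\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:packet}]
We use the complex WKB construction (see \cite{DSZ}), keeping track of the parameters. In normal coordinates at $x$ put
$$p=\nabla\pi(x)/\Lambda,\qquad H=\varrho\nabla^2\pi(x)/\Lambda,\qquad\kappa=k/\Lambda .$$
Then $|p|^2+\kappa^2=1$, $|H|\leq1$, and $H(p,p)+H(\xi,\xi)\geq\eta$ for some unit vector $\xi\perp p$. Assume $\xi=e_1$ and put $\zeta=p+i\xi$, so that $\zeta\cdot\zeta=-\kappa^2$. We first find a complex symmetric matrix $T$ with
\begin{equation}\label{eq:T}
T\zeta=0,\qquad\re T\leq H-\tfrac\eta4I,\qquad|T|\leq C/\eta .
\end{equation}

If $|p|\geq\eta/100$, choose $t\in[\eta/2,1]$ so that $T_1=H-tI$ satisfies $T_1(p,p)+T_1(\xi,\xi)=0$. This is exactly the condition for the existence of a real symmetric $T_2$ with $T_2\xi=T_1p$ and $T_2p=-T_1\xi$. We can take $|T_2|\leq C/|p|$, and we put $T=T_1+iT_2$.

If $|p|<\eta/100$, put $T=-\frac{10}\eta(I+\kappa^{-2}\zeta\zeta^{\mathsf T})$. For $v=(v_1,v')$ we have $\re T(v,v)\leq\frac\eta{100}v_1^2-\frac{10}\eta|v'|^2$ and $H(v,v)\geq0.49\eta v_1^2-\frac3\eta|v'|^2$. So \eqref{eq:T} holds again.

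Let $y$ be the normal coordinates divided by $\eta\varrho$, and let $h=(\eta\varrho\Lambda)^{-1}\leq\eta^{19}$. In the rescaled metric the equation is $h^2\Delta w=\kappa^2w$. We take $w=e^{\phi/h}\sum_{j\leq L}h^ja_j$ with polynomials $\phi,a_j$ which solve
$$\langle\nabla\phi,\nabla\phi\rangle=-\kappa^2,\qquad2\langle\nabla\phi,\nabla a_j\rangle-(\Delta\phi)a_j=\Delta a_{j-1},\qquad a_{-1}=0,$$
to high order at $y=0$. We require $\phi=\zeta\cdot y+\frac\eta2T(y,y)+O(|y|^3)$, with no remainder on $\{y_1=0\}$. This is consistent with the first equation because $T\zeta=0$. On $\{y_1=0\}$ we prescribe $a_j=0$ for $j\geq1$, and we let $a_0$ be one of $1,y_2,\dots,y_n$. Since $\zeta_1=i$, this hyperplane is non-characteristic. The Taylor coefficients are thus determined recursively, and they are bounded in terms of $L$ and $g$. We obtain
$$(h^2\Delta-\kappa^2)w=O\big((|y|+h)^L\big)e^{\phi/h},$$
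and each derivative costs a factor $O(1/h)$.

By \eqref{eq:T} and $\pi\leq V$, for $|y|\leq\eta^3$ we have
$$e^{V(x)}|e^{\phi/h}|\leq e^V\exp(-c\eta^2|y|^2/h).$$
Multiply $w$ by $e^{V(x)}$ and by a cutoff to the ball $|y|\leq\eta^3$. Relative to $e^V$, the cutoff error is at most $k^{C}\exp(-c\eta^{-11})$, and the other error is $O((h/\eta^2)^{L/2})=O(\eta^{8L})$. Differentiating $j$ times and returning to the original units costs at most $k^{C_j}$, because $1/\varrho\leq\Lambda\leq k^C$. Taking $L$ large in terms of $m$ gives the required estimates.

Finally, take the real and imaginary parts of the packet with datum $1$, and the real parts of the packets with data $y_j$, $2\leq j\leq n$. After division by $e^{V(x)}$, their values and $y$-gradients at $0$ are
$$(1,\ O(1/h)),\qquad(0,\ (h^{-1}+O(1))e_1),\qquad(0,\ e_j+O(1)e_1).$$
The matrix with these rows has an inverse of norm at most $k^C$, also in the original units.
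\end{proof}

\end{document}
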